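# Gauge transformations of Gaussian measures at the sharp regularity, and invariant measures for the derivative NLS at arbitrary mass

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nahmod, Rey-Bellet, Sheffield and Staffilani proved, under a Novikov condition, that certain gauge transformations of the Brownian bridge are absolutely continuous. They deduced that the Thomann–Tzvetkov measure is invariant for the periodic derivative NLS at small mass. We prove quasi-invariance for measurable gauges, with no integrability condition, for the Gaussian measures of covariance $(1+|D|^{2s})^{-1}$, $s>0$. For the derivative NLS gauge this gives the range $s>1/4$, which we show is sharp; the known range was $s>1/2$. We also remove the mass restriction from the invariance theorem. For this we prove the equicontinuity conjecture of Killip, Ntekoume and Vişan on the circle.

## 1. Introduction

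Let $\mathbb T=\mathbb R/2\pi\mathbb Z$, $u=\sum u_ne^{inx}$ and $\langle f,g\rangle=\int\bar fg\,dx$. Let $P_M$ be the projection onto the frequencies $|n|\le M$, and $E_M$ its range. For $s>0$ put $A=1+|D|^{2s}$ and $a_n=1+|n|^{2s}$.

Let $\gamma_s$ be the Gaussian measure with formal density $e^{-\langle u,Au\rangle/2}$. Thus the $u_n$ are independent complex Gaussians with $\mathbb E|u_n|^2=1/(\pi a_n)$. We regard $\gamma_s$ as a measure on $X=H^{-1/2}(\mathbb T)$. It is carried by functions only when $s>1/2$.

The derivative nonlinear Schrödinger equation is
$$u_t-iu_{xx}=(|u|^2u)_x. \tag{DNLS}$$
Its gauge maps are
$$\mathcal G_\alpha u=e^{i\alpha J(u)}u,\qquad J(u)=\partial_x^{-1}\big(|u|^2-m(u)\big),\qquad m(u)=\tfrac1{2\pi}\|u\|_2^2,$$
where the primitive has mean zero. The measure associated with the energy is
$$d\nu=e^{-\mathcal V(u)/2}\,d\gamma_1,\qquad \mathcal V(u)=\tfrac32\operatorname{Im}\int u^2\bar u\,\bar u_x+\tfrac12\int|u|^6 .$$
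Here $\mathcal V(u)$ means the limit in probability of $\mathcal V(P_Mu)$.

### Previous results

**Gauge transformations.** The paper [NRSS] treats the Brownian bridge, and through it $\gamma_1$. The phase is a $C^1$ function determined by $|u|$, and a Novikov condition is assumed. Genovese, Lucà and Valeri [GLV] treated $\mathcal G_\alpha$ for integer $s\ge2$ at small mass.

The best result I know is due to Genovese, Lucà and Tzvetkov [GLT]. For $s>1/2$, they show that $\gamma_s$ restricted to any $L^2$ ball is quasi-invariant under $\mathcal G_\alpha$, with density in some $L^p$, $p>1$. They describe the restriction $s>1/2$ as "most likely optimal", note that lower $s$ would need a renormalisation, and leave the identification of the density open for $s\ne1$.

**Invariant measures.** Thomann and Tzvetkov [TT] showed that $1_{\{\|u\|_2\le B\}}\nu$ is finite for small $B$. Its invariance for small $B$ was proved in [NORS, NRSS]. The later invariant measures of [GLV, Br] also require small mass.

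**Deterministic theory on the circle.** Killip, Ntekoume and Vişan [KNV] proved global well-posedness in $H^\sigma$, $1/6\le\sigma<1/2$, and $L^2$-equicontinuity of orbits, when $\|u\|_2^2<4\pi$. They conjectured equicontinuity at every mass; on the line this was proved in [HKV]. Bahouri and Perelman [BP] recently proved global well-posedness in $H^1(\mathbb T)$ at every mass. Since $\gamma_1(H^1)=0$, these results do not cover $\gamma_1$-typical data of large mass.

### New results

Let $\mathcal T$ be the space of real trigonometric polynomials. For $r>1/2$, the map $(\phi,u)\mapsto e^{i\phi}u$ is continuous from $H^r(\mathbb T;\mathbb R)\times X$ to $X$.

Call a Borel map $\Phi:X\to H^r(\mathbb T;\mathbb R)$ *gauge invariant* if, for each $\psi\in\mathcal T$,
$$\Phi(e^{i\psi}u)=\Phi(u)\qquad\gamma_s\text{-a.s.}$$
When $s>1/2$, every Borel function of $|u|$ has this property. Put $G_\Phi u=e^{i\Phi(u)}u$. For $\phi\in\mathcal T$ define
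$$q_\phi(v)=\tfrac12\langle e^{i\phi}v,Ae^{i\phi}v\rangle-\tfrac12\langle v,Av\rangle,\qquad Q_\phi(u)=\lim_{M\to\infty}q_\phi(P_Mu).$$
Lemma 5 shows that this limit exists.

**Theorem 1.** *Let $s>0$, $r\ge s$ and $r>1/2$. For every gauge invariant $\Phi:X\to H^r$, the measures $(G_\Phi)_*\gamma_s$ and $\gamma_s$ are equivalent, and*
$$\frac{d(G_\Phi)_*\gamma_s}{d\gamma_s}(u)=\lim_{N\to\infty}\exp\big(-Q_{-P_N\Phi(u)}(u)\big)\quad\text{in }L^1(\gamma_s). \tag{1}$$
*If $\Phi'$ is another such map, then $G_{\Phi'}\circ G_\Phi=G_{\Phi+\Phi'}$ a.s., and for all $\delta>0$,*
$$\|(G_\Phi)_*\gamma_s-(G_{\Phi'})_*\gamma_s\|_{TV}\le C_{s,r}\,\delta+2\gamma_s\big(\|\Phi-\Phi'\|_{H^r}>\delta\big). \tag{2}$$

No continuity, differentiability or integrability in $u$ is assumed. For $s=1$ and phases vanishing at $x=0$, conditioning on $u(0)$ gives equivalence for the Brownian bridge with almost every endpoint.

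For $s>1/2$ the space $H^s$ is optimal, even for a deterministic phase $\phi$. Indeed, equivalent Gaussian measures have the same Cameron–Martin space. This forces $e^{i\phi}\in H^s$, and hence $\phi\in H^s$.

**Theorem 2.** *Let $\alpha\ne0$ be real.*

*(a) If $s>1/4$, then $\mathcal G_\alpha(P_Mu)$ converges in $X$, $\gamma_s$-a.s. The limit is $G_{\alpha J}u$, where $J(u)=\lim J(P_Mu)$ satisfies the hypotheses of Theorem 1. Its law is therefore equivalent to $\gamma_s$, with density (1).*

*(b) If $0<s\le1/4$, then $\mathbb E\|\mathcal G_\alpha(P_Mu)\|_{H^{-1}}^2\to0$.*

Fix a small $\varepsilon_0>0$, and let $\mathcal Y$ be the space with norm $\|\langle n\rangle^{2/3-\varepsilon_0}u_n\|_{\ell^3}$. Then $\gamma_1(\mathcal Y)=1$, and DNLS is locally well posed in $\mathcal Y$ [GH].

**Theorem 3.** *For $\gamma_1$-almost every initial datum, with no restriction on the mass, the solution of DNLS is global in $\mathcal Y$. The $\sigma$-finite measure $\nu$ is invariant, and so is $1_{\{\|u\|_2\le B\}}\nu$ for every $B$. There is an invariant probability measure equivalent to $\gamma_1$.*

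**Theorem 4.** *Every compact set $K\subset L^2(\mathbb T)$ lies in a compact, translation invariant set $K^*\subset L^2(\mathbb T)$ that is preserved by DNLS. This applies to smooth solutions and to their limits in $C_tL^2_x$, for as long as they exist.*

On the circle, a set is bounded and equicontinuous in $L^2$ exactly when it is precompact. So Theorem 4 proves [KNV, Conjecture 1.1] on the circle.

I do not claim $L^p$ bounds for the density (1), nor that $\nu$ is finite on large $L^2$ balls. The only PDE estimates used are the deterministic local ones of [GH, NORS], stated in §5.3.

## 2. Proof of Theorem 1

Write $\gamma=\gamma_s$. As in [NRSS], we use that an invariant phase behaves like a deterministic one. We then compare the rotations by $\Phi$ and $-\Phi$, so that the singular first-order terms cancel. This device comes from Pfister's proof of the Mermin–Wagner theorem [Pf].

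### 2.1 Deterministic phases

**Lemma 5.** *(a) Almost surely, $Q_\phi(u)$ exists for all $\phi\in\mathcal T$ and is continuous in $\phi$ on each $\mathcal T\cap E_N$.*

*(b) For $\phi\in\mathcal T$, the law of $e^{-i\phi}u$ is $e^{-Q_\phi}\gamma$.*

*Proof.* (a) Taylor's formula gives
$$e^{-i\phi}Ae^{i\phi}-A=i[A,\phi]-\int_0^1(1-t)\,e^{-it\phi}[[A,\phi],\phi]\,e^{it\phi}\,dt.$$
In the Fourier basis the double commutator is a band matrix with entries $O(\langle n\rangle^{2s-2})$. So the integral is a bounded operator $H^{s-1}\to H^{1-s}$, depending continuously on $\phi\in\mathcal T\cap E_N$. Since $u\in H^{s-1}$ a.s., its contribution converges and is continuous in $\phi$.

The band matrix $[A,\phi]$ has zero diagonal and entries $O(\langle n\rangle^{2s-1})$. Hence $\langle P_Mu,i[A,\phi]P_Mu\rangle$ is a martingale with variance $\lesssim\sum\langle n\rangle^{-2}$. It is linear in $\phi$, so almost surely it converges for all $\phi\in\mathcal T$ at once.

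(b) The operator $B=A^{1/2}\phi A^{-1/2}$ is bounded and banded. The entries of $B-B^*$ are $O(\langle n\rangle^{-1})$, so $B-B^*$ is Hilbert–Schmidt. Put $\xi=A^{1/2}u$, $B_M=P_MBP_M$, and
$$S=e^{-iB^*}e^{iB}-1,\qquad S_M=e^{-iB_M^*}e^{iB_M}-1=\int_0^1e^{-itB_M^*}\,i(B_M-B_M^*)\,e^{itB_M}dt.$$
Then $q_\phi(P_Mu)=\frac12\langle\xi,P_MSP_M\xi\rangle$. Since $B_M\to B$ and $B_M^*\to B^*$ strongly, $S_M\to S$ in Hilbert–Schmidt norm.

The map $U_M=\exp(iP_M\phi P_M)$ is unitary on $E_M$ and fixes the other modes. A finite-dimensional change of variables gives $\det(1+S_M)=1$ and
$$\int f(U_M^{-1}u)\,d\gamma=\int f(u)\,e^{-\langle\xi,S_M\xi\rangle/2}\,d\gamma. \tag{3}$$

Let $e_n$ be the orthonormal Fourier basis, and suppose $\phi\in E_N$. Then $B_M^je_n=B^je_n$ whenever $jN\le M-|n|$. The exponential series therefore gives, for $|n|\le M$,
$$|\langle e_n,(S_M-S)e_n\rangle|\le\min\big(\|S_M-S\|,\;C_\phi2^{-(M-|n|)}\big).$$
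Thus $\operatorname{tr}(S_M-P_MSP_M)\to0$. For Hermitian $T$ on $E_M$, the variable $\frac12\langle\xi,T\xi\rangle$ has mean $\operatorname{tr}T$ and variance $\|T\|_{HS}^2$. It follows that $\frac12\langle\xi,S_M\xi\rangle\to Q_\phi$ in probability.

The eigenvalues $\lambda_j$ of $S_M$ satisfy $1+\lambda_j\ge e^{-2\|B\|}$. So for $p>1$ close to $1$,
$$\log\mathbb E\,e^{-p\langle\xi,S_M\xi\rangle/2}=\sum_j\big(p\log(1+\lambda_j)-\log(1+p\lambda_j)\big)\lesssim\|S_M\|_{HS}^2 .$$
The densities in (3) are therefore uniformly integrable. Also $U_M^{-1}u\to e^{-i\phi}u$ in $X$. Let $M\to\infty$ in (3), with $f$ bounded and continuous. ∎

### 2.2 The two-sided estimate

**Lemma 6.** *There is $W\in L^1(\gamma)$ such that almost surely*
$$|Q_\phi(u)+Q_{-\phi}(u)|\le W(u)\,\|\phi\|_{H^r}^2\qquad\text{for all }\phi\in\mathcal T\text{ with }\|\phi\|_{H^r}\le1.$$

*Proof.* We may assume $r=s$ if $s>1/2$, and $1/2<r<1$ otherwise. Put $g=e^{i\phi}$ and $\epsilon=\|\phi\|_{H^r}$. Since $H^r$ is an algebra, $\|g-1\|_{H^r}\lesssim\epsilon$. For smooth $v$,
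$$b(v):=2q_\phi(v)+2q_{-\phi}(v)=-\langle v,[[A,g],\bar g]v\rangle .$$
We will find a norm such that $\mathbb E\|u\|_*^2<\infty$ and
$$|b(v)|\lesssim\epsilon^2\|v\|_*^2. \tag{4}$$
This suffices. Jensen's inequality gives $\mathbb E\|P_Mu\|_*^2\le\mathbb E\|u\|_*^2$, so $W=C\liminf_M\|P_Mu\|_*^2$ is integrable by Fatou's lemma.

*Case $s>1$.* Write $n'=n+k+l$. The second difference $a_{n'}-a_{n+k}-a_{n+l}+a_n$ is $O\big(|k||l|(|n|+|k|+|l|)^{2s-2}\big)$. Hence
$$|b(v)|\lesssim\sum_{n,k,l}(|n|+|k|+|l|)^{2s-2}\,|kg_k|\,|lg_{-l}|\,|v_n|\,|v_{n'}|.$$
The two largest of $|n|,|n'|,|k|,|l|$ are comparable. We may therefore replace the first factor by a weight $\langle\cdot\rangle^{s-1}$ on each of these two frequencies.

Fix $0<\beta<\min(s-1,1/2)$, and put $1/p=1-\beta$ and $1/q=1/2+\beta$. Place a $g$-factor in $\ell^2$ if it carries a weight, and in $\ell^q$ otherwise. In both cases its norm is $\lesssim\epsilon$. Place a $v$-factor in $\ell^p$ if it carries a weight, and in $\ell^1$ otherwise.

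The four reciprocal exponents always sum to $3$. Young's inequality gives (4) with
$$\|v\|_*=\|v_n\|_{\ell^1}+\|\langle n\rangle^{s-1}v_n\|_{\ell^p}.$$
Since $s>1$ and $1<p<2$, Minkowski's inequality gives $\mathbb E\|u\|_*^2<\infty$.

*Case $s=1$.* Here $b(v)=2\int\phi_x^2|v|^2$. Take $\|v\|_*=\|v\|_\infty$.

For $s<1$ we use kernels. Write $|n|^{2s}=\sum_LL^{2s}\chi(n/L)$, summed over dyadic $L\ge1$, with $\chi\in C_c^\infty(\mathbb R\setminus\{0\})$ even. The periodic kernel $K_L$ of $\chi(D/L)$ satisfies
$$|\partial^jK_L(x)|\lesssim L^jw_L(x)\quad(j=0,1,2),\qquad w_L(x)=L(1+L|x|)^{-4},$$
where $|x|$ is the distance to $0$ in $\mathbb T$. Put $d(x,y)=g(x)-g(y)$ and $F_L=K_L(x-y)|d(x,y)|^2$. Then
$$b(v)=-\sum_LL^{2s}\iint F_L(x,y)\,\bar v(x)v(y)\,dx\,dy .$$

*Case $1/2<s<1$.* We have $\sum_LL^{2s}w_L(x)\lesssim|x|^{-1-2s}$. The Gagliardo formula for the $H^s$ seminorm of $g$ gives (4) with $\|v\|_*=\|v\|_\infty$.

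*Case $0<s\le1/2$.* Choose $\kappa$ with $1/2-s<\kappa<r-s$. Let $\|\cdot\|_*$ be the norm of $B^{-\kappa}_{\infty,\infty}$. It has finite Gaussian moments because $-\kappa<s-1/2$.

Let $\delta_h$ be the difference operator with step $h$, so that $\|\delta_hg\|_2\lesssim\epsilon|h|^r$. Suppose $|h|,|h'|\le1/L$. In $L^2(w_L(x-y)\,dx\,dy)$:

- $d$, and its translates by at most $1/L$ in each variable, have norm $\lesssim\epsilon L^{-r}$;
- $\delta_h^xd$ and $\delta_{h'}^yd$ have norms $\lesssim\epsilon|h|^r$ and $\lesssim\epsilon|h'|^r$;
- $\delta_h^x\delta_{h'}^yd=0$.

The discrete Leibniz rule and Cauchy–Schwarz now give, for $j,j'\in\{0,1\}$,
$$\|(\delta^x_h)^j(\delta^y_{h'})^{j'}F_L\|_{L^1(\mathbb T^2)}\lesssim\epsilon^2L^{-2r}(L|h|)^{jr}(L|h'|)^{j'r}. \tag{5}$$
By the triangle inequality, (5) extends to all real $h,h'$.

Write $v=\sum_{N\ge L}v^N$, where $v^L$ collects the Littlewood–Paley blocks up to $L$ and the other terms are single blocks. Then $\|v^N\|_\infty\lesssim N^\kappa\|v\|_*$. For $N>L$ we have $v^N=\int N\vartheta(Nh)\,v^N(\cdot-h)\,dh$, with a fixed real Schwartz function $\vartheta$ of integral zero. Moving this convolution onto $F_L$ produces a difference. So (5) gives
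$$\Big|\iint F_L\,\overline{v^N(x)}\,v^{N'}(y)\Big|\lesssim\epsilon^2L^{-2r}(L/N)^r(L/N')^r(NN')^\kappa\|v\|_*^2 .$$
Summing over $N,N'\ge L$, and then over $L$, gives
$$|b(v)|\lesssim\epsilon^2\|v\|_*^2\sum_LL^{2(s+\kappa-r)}.$$
The last sum is finite, which proves (4). ∎

### 2.3 Random phases

Call a gauge invariant map $\Psi$ *simple* if it takes countably many values $\psi_k$, all in $\mathcal T$. Its level sets $\Omega_k$ are invariant, up to null sets, under multiplication by $e^{i\psi}$ for each $\psi\in\mathcal T$. By Lemma 5,
$$\int f(G_\Psi u)\,d\gamma=\sum_k\int(f1_{\Omega_k})(e^{i\psi_k}u)\,d\gamma=\int fZ_\Psi\,d\gamma,\qquad Z_\Psi(u)=e^{-Q_{-\Psi(u)}(u)}.$$
In particular $\mathbb EZ_{\Psi}=\mathbb EZ_{-\Psi}=1$.

Suppose $\|\Psi\|_{H^r}\le\delta\le1$ everywhere. The inequality $(\sqrt z-1)^2\le z-1-\log z$ and Lemma 6 give
$$\sum_\pm\mathbb E\big(\sqrt{Z_{\pm\Psi}}-1\big)^2\le\mathbb E\big[Q_\Psi+Q_{-\Psi}\big]\le\delta^2\,\mathbb EW .$$
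By Cauchy–Schwarz, $\|Z_\Psi-1\|_{L^1}\le C\delta$.

For a general simple $\Psi$, replace it by $\Psi1_{\{\|\Psi\|_{H^r}\le\delta\}}$, which is again simple. This changes the image measure by at most $2\gamma(\|\Psi\|_{H^r}>\delta)$ in total variation. For simple $\Psi,\Psi'$ we have $G_\Psi=G_{\Psi'}\circ G_{\Psi-\Psi'}$ a.s., and push-forward contracts total variation. This proves (2) for simple maps; for $\delta>1$ it is trivial.

Now let $\Phi$ be any gauge invariant map. Choose Borel maps $\pi_n$ from $H^r$ into a countable subset of $\mathcal T$, with $\|\pi_n\phi-\phi\|_{H^r}\le1/n$. The maps $\Psi_n=\pi_n\circ\Phi$ are simple, and by (2) their densities are Cauchy in $L^1$. Since $G_{\Psi_n}\to G_\Phi$ pointwise, the limit is the density of $(G_\Phi)_*\gamma$. Thus $(G_\Phi)_*\gamma\ll\gamma$, and (2) passes to the limit.

If $\Phi$ takes values in $E_N$, we can choose $\Psi_n$ with values in $E_N$. Lemma 5(a) then identifies the density as $e^{-Q_{-\Phi}}$. Applying (2) to $P_N\Phi$ and $\Phi$ gives (1) in general.

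Next, suppose gauge invariant maps $\Phi_n$ converge pointwise to $\Phi$ in $H^r$. Then
$$f\circ G_{\Phi_n}\to f\circ G_\Phi\ \text{ in probability, for every Borel }f:X\to\mathbb C. \tag{6}$$
This is clear for continuous $f$. It extends to Borel $f$ by Lusin's theorem, because (2) makes the densities uniformly integrable.

Finally, let $\Phi'$ be gauge invariant. Then $\Phi'\circ G_{\Psi_n}=\Phi'$ a.s. Applying (6) to the Fourier coefficients of $\Phi'$ gives $\Phi'\circ G_\Phi=\Phi'$ a.s., which is the composition law. Hence
$$\gamma=(G_\Phi)_*(G_{-\Phi})_*\gamma\ll(G_\Phi)_*\gamma .$$
This completes the proof of Theorem 1. ∎

## 3. Proof of Theorem 2

We first record a commutator bound. Suppose $|u_n|\lesssim\langle n\rangle^{-\sigma}$ with $0<\sigma\le1$; this holds a.s. when $\sigma<s$. For smooth $g$ put $v=gP_Mu$ and $\tilde v=P_M(gu)$. Then
$$\sum_n|\tilde v_n-v_n|\le\sum_k|g_k|\sum_{||n|-M|\le|k|}|u_n|=O(M^{-\sigma}). \tag{7}$$
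The Fourier coefficients of $v,\tilde v$ are $O(1)$, and those of $v_x,\tilde v_x$ are $O(M^{1-\sigma})$.

**(a)** For $k\ne0$, the $k$th Fourier coefficient of $|P_Mu|^2$ is a martingale in $M$. Its second moment is at most
$$C\sum_n(a_na_{n+k})^{-1}\lesssim|k|^{-\beta}\qquad\text{for every }\beta<\min(4s-1,2s).$$
So $J(P_Mu)$ is an $L^2$-bounded martingale in $H^r$ whenever $r<\min(2s,s+\frac12)$. Since $s>1/4$, we can choose such an $r$ with $r\ge s$ and $r>1/2$. Let $J(u)$ be the limit, and set $J(u)=0$ on the null set where the limit does not exist.

Take $g=e^{i\psi}$ with $\psi\in\mathcal T$. By Lemma 5, the limit exists a.s. at both $u$ and $gu$. By (7), every Fourier coefficient of
$$|P_M(gu)|^2-|P_Mu|^2=|\tilde v|^2-|v|^2$$
tends to zero. Thus $J$ is gauge invariant. Continuity of $(\phi,u)\mapsto e^{i\phi}u$ gives $\mathcal G_\alpha(P_Mu)\to G_{\alpha J}u$, and Theorem 1 applies.

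**(b)** Put $v^M=\mathcal G_\alpha(P_Mu)$ and $\Gamma_M(x,y)=\mathbb E\,v^M(x)\overline{v^M(y)}$. It suffices to show that $\Gamma_M\to0$ in $L^1(\mathbb T^2)$, since then $\sup_n\mathbb E|v^M_n|^2\to0$.

Fix $0\le y<x<2\pi$, and put $V=1_{[y,x]}-(x-y)/2\pi$. Then $|V|\le1$ and
$$J(P_Mu)(x)-J(P_Mu)(y)=\langle P_Mu,VP_Mu\rangle .$$
Let $\mathsf C=2A^{-1}P_M$ be the covariance of $P_Mu$, and let $T=\mathsf C^{1/2}V\mathsf C^{1/2}$. Diagonalising $T$ gives
$$\Gamma_M(x,y)=\frac{\big[\mathsf C^{1/2}(1-i\alpha T)^{-1}\mathsf C^{1/2}\big](x,y)}{\det(1-i\alpha T)},$$
where the numerator is the value of an integral kernel.

The denominator satisfies $|\det(1-i\alpha T)|^2\ge1+\alpha^2\|T\|_{HS}^2$. The Fourier coefficient $V_1$ is nonzero and $s\le1/4$, so
$$\|T\|_{HS}^2\gtrsim|V_1|^2\sum_{0\le n<M}(a_na_{n+1})^{-1}\to\infty .$$

It remains to dominate the numerator. Splitting the Fourier series at $|n|=1/|z|$ and summing by parts gives $|\mathsf C(z)|\lesssim\omega(z):=|z|^{2s-1}$, uniformly in $M$. By Young's inequality, some convolution power $\omega^{*\ell}$ lies in $L^2$. Expand
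$$(1-i\alpha T)^{-1}=\sum_{j<2\ell}(i\alpha T)^j+(i\alpha)^{2\ell}\,T^\ell(1-i\alpha T)^{-1}T^\ell .$$
The $j$th term contributes a multiple of the kernel of $(\mathsf CV)^j\mathsf C$, which is $O(\omega^{*(j+1)}(x-y))$. The last term contributes the kernel of $(\mathsf CV)^\ell R\,(V\mathsf C)^\ell$, with $R$ uniformly bounded on $L^2$. That kernel is $O(\|\omega^{*\ell}\|_2^2)$.

These bounds are integrable and independent of $M$. Dominated convergence finishes the proof. ∎

## 4. Proof of Theorem 4

We use the rotation number of the Kaup–Newell spectral problem, in the spirit of Johnson and Moser [JM]. It is conserved and weakly continuous, and we show that it determines the mass of every $L^2$ potential. A related constraint on Dirichlet eigenvalues of $H^1$ potentials is used in [BP].

For $u\in L^2(\mathbb T)$ consider
$$\psi_x=U\psi,\qquad U=\begin{pmatrix}-i\eta^2&\eta u\\ \eta\bar u&i\eta^2\end{pmatrix}.$$
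The ratio $z=\psi_2/\psi_1$ solves
$$z'=\eta\bar u+2i\eta^2z-\eta uz^2. \tag{8}$$
For $\eta>0$ the circle $z=e^{i\theta}$ is invariant, and on it
$$\theta'=2\eta^2-2\eta\operatorname{Im}(ue^{i\theta}). \tag{9}$$

Define $\varrho(u,\eta)=\lim_{x\to\infty}2\pi\theta(x)/x$. This is Poincaré's translation number of the period map $f:\theta(0)\mapsto\theta(2\pi)$. It does not depend on $\theta(0)$, it lies between the extrema of $f(\theta)-\theta$, and it is continuous in $f$ for the uniform norm. It is unchanged when $u$ is translated.

**Weak continuity.** Let $u^k\rightharpoonup u$ in $L^2$, and fix $\eta$ and $\theta(0)$. The solutions of (9) are bounded in $H^1(0,2\pi)$. Every uniform limit point solves (9) with potential $u$. So the period maps converge pointwise, and hence uniformly, since they are monotone. Thus $\varrho(u^k,\eta)\to\varrho(u,\eta)$.

**Conservation.** For a smooth solution of DNLS and $\eta>0$, put
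$$V=\begin{pmatrix}-i\mathsf a&\mathsf b\\ \bar{\mathsf b}&i\mathsf a\end{pmatrix},\qquad\mathsf a=2\eta^4+\eta^2|u|^2,\qquad\mathsf b=2\eta^3u+\eta(iu_x+|u|^2u).$$
Direct computation gives $U_t-V_x+[U,V]=0$. So $\psi_x=U\psi$ and $\psi_t=V\psi$ can be solved together, and both equations preserve $|\psi_1|^2-|\psi_2|^2$.

For a nonzero solution with $|\psi_1|=|\psi_2|$, we get $\theta_t=2\mathsf a-2\operatorname{Im}(\mathsf be^{i\theta})$. This is bounded uniformly in $x\in\mathbb R$ on compact time intervals. Hence $\varrho(u(t),\eta)$ is constant in $t$. By continuity, the same holds for $C_tL^2_x$ limits of smooth solutions.

**Lemma 7.** *If $u,v\in L^2(\mathbb T)$ and $\varrho(u,\eta)=\varrho(v,\eta)$ for all $\eta>0$, then $\|u\|_2=\|v\|_2$.*

*Proof.* Let $I=[x_0,x_1]$ be an interval with $M_I=\int_I|u|^2\le1/2$. Let $\eta=a+ib$ lie in the sector $\Sigma=\{0\le b\le a\}$. Take the solution with $\psi(x_0)=(1,0)$, so that $z(x_0)=0$, and put
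$$F(\eta)=\eta\int_Iuz\,dx .$$

*Step 1: $|z|<1$ on $I$.* For $p=|z|^2$, equation (8) gives
$$p'=-8abp+2a(1-p)\operatorname{Re}(uz)+2b(1+p)\operatorname{Im}(uz). \tag{10}$$
Suppose $b>0$. Wherever $1-b/a\le p\le1$, we have
$$p'\le-8abp+6b|u|\sqrt p\le\frac{9b}{8a}|u|^2 .$$
Since $\frac98M_I<1$, the function $p$ cannot cross this layer. So $p<1$.

If $b=0$, then (10) gives $1-p(x)=\exp\big(-2a\int_{x_0}^x\operatorname{Re}(uz)\big)>0$. In particular,
$$1-|z(x_1)|^2=e^{-2\operatorname{Re}F(\eta)}\quad\text{and}\quad\operatorname{Re}F(\eta)\ge0\qquad(\eta\ge0). \tag{11}$$
Thus $\psi_1$ does not vanish for $\eta\in\Sigma$. The function $F$ is continuous on $\Sigma$ and holomorphic inside, and $|F(\eta)|\le C|\eta|$.

*Step 2: $F\to iM_I/2$ at infinity along each ray $\arg\eta\in(0,\pi/4]$.* From (8), $p'\le-8abp+4|\eta||u||z|$. Integrating over $I$ gives
$$\|\eta z\|_{L^2(I)}\le\frac{|\eta|^2}{2ab}\|u\|_{L^2(I)} .$$
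So $y=\eta z$ is bounded in $L^2(I)$ along the ray, and $uz^2\to0$ in $L^1(I)$. Equation (8) reads $\eta^{-2}y'=\bar u+2iy-uz^2$. Therefore $y\to i\bar u/2$ in distributions, and hence weakly in $L^2(I)$. It follows that $F=\int_I uy\to iM_I/2$.

*Step 3: convergence in measure on the real axis.* Put $H=F-iM_I/2$. The function $e^{-H}$ is bounded on both sides of $\Sigma$, and it is $O(e^{C|\eta|})$. By Phragmén–Lindelöf, $\operatorname{Re}H\ge-c/2$ on $\Sigma$ for some $c>0$.

Hence $\Theta=H/(H+c)$ satisfies $|\Theta|\le1$. By (11), $\operatorname{Re}\Theta\ge|\Theta|^2$ on the positive real axis. Let $\varpi$ be the harmonic measure of $\Sigma$ seen from $e^{i\pi/8}$. Then
$$\operatorname{Re}\Theta(Re^{i\pi/8})=\int_{\partial\Sigma}\operatorname{Re}\Theta(R\zeta)\,d\varpi(\zeta).$$
As $R\to\infty$, the left side and the integral over the upper ray tend to zero, by Step 2. Hence $\int_1^2|\Theta(R\tau)|^2d\tau\to0$. So $F(R\tau)\to iM_I/2$ in measure on $\tau\in[1,2]$.

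*Step 4: the rotation number.* For real $\eta$, the vector $(\bar\psi_2,\bar\psi_1)$ is a second solution of the linear system. So the solution of (9) with $\theta(x_0)=\theta_0$ is
$$\theta=\theta_0-2\arg w,\qquad w=\psi_1+e^{i\theta_0}\bar\psi_2,$$
with the continuous branch of the argument. We have $|w/\psi_1-1|=|z|<1$ throughout $I$. The continuous logarithm of $\psi_1$ at $x_1$ is $-i\eta^2|I|+F$. Hence, for every $\theta_0$,
$$\big|\theta(x_1)-\theta(x_0)-2\eta^2|I|+2\operatorname{Im}F\big|\le2\arcsin|z(x_1)|. \tag{12}$$

Partition $[0,2\pi]$ into finitely many intervals on which both $u$ and $v$ have mass at most $1/2$. By Step 3, there is one real sequence $\eta_j\to\infty$ along which $F\to iM_I/2$ for all these intervals and both potentials. Along it $z(x_1)\to0$, by (11). Summing (12) over the intervals gives
$$\varrho(u,\eta_j)-4\pi\eta_j^2\to-\|u\|_2^2,$$
and likewise for $v$. ∎

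To prove Theorem 4, set
$$K^*=\{v\in L^2:\ \varrho(v,\cdot)=\varrho(u,\cdot)\text{ for some }u\in K\}.$$
This set contains $K$, and it is preserved by translations and by DNLS.

Let $v^k\in K^*$ correspond to $u^k\in K$. By Lemma 7, $\|v^k\|_2=\|u^k\|_2$. Pass to a subsequence with $u^k\to u\in K$ and $v^k\rightharpoonup v$. Weak continuity gives $\varrho(v,\cdot)=\varrho(u,\cdot)$, so $v\in K^*$. By Lemma 7 again, $\|v\|_2=\|u\|_2=\lim\|v^k\|_2$. Therefore $v^k\to v$ strongly, and $K^*$ is compact. ∎

## 5. Proof of Theorem 3

From now on $\gamma=\gamma_1$ and $G=\mathcal G_{-1}$. For smooth $v$ put $j(v)=\operatorname{Im}(\bar vv_x)$ and $\mathcal I(v)=\int|v|^2j(v)$. Then $\mathcal V(v)=-\frac32\mathcal I(v)+\frac12\int|v|^6$. The gauged energy of [NORS] is $\mathcal E(v)=\int|v_x|^2+\mathcal N(v)$, where, with $m=m(v)$,
$$\mathcal N(v)=\tfrac12\mathcal I(v)-2m\int j(v)-\tfrac12m\int|v|^4+2\pi m^3 .$$

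### 5.1 The gauged measure, without a cutoff

We have
$$j(P_Mu)=\sum_{|n_1|,|n_2|\le M}\tfrac{n_1+n_2}2\,u_{n_1}\bar u_{n_2}e^{i(n_1-n_2)x}.$$
So for a trigonometric polynomial $f$, the sequence $\int f\,j(P_Mu)$ is an $L^2$-bounded martingale. Denote its almost sure limit by $j(u)[f]$.

**Lemma 8.** *The sequences $\mathcal I(P_Mu)$ and $j(u)[P_L|u|^2]$ converge in probability to the same limit $\mathcal I(u)$.*

*Proof.* Put $R_{L,M}=\int j(P_Mu)\,(1-P_L)|P_Mu|^2$. For fixed $L$, we have $\mathcal I(P_Mu)-R_{L,M}\to j(u)[P_L|u|^2]$ a.s. So it suffices to prove that $\sup_M\mathbb E|R_{L,M}|\to0$ as $L\to\infty$. Now
$$R_{L,M}=\pi\sum(n_1+n_2)\,u_{n_1}\bar u_{n_2}u_{n_3}\bar u_{n_4},$$
summed over $n_1-n_2+n_3-n_4=0$, $|n_1-n_2|>L$ and $|n_i|\le M$.

If $n_1\ne n_4$, the sets $\{n_1,n_3\}$ and $\{n_2,n_4\}$ are disjoint. Two such monomials are orthogonal unless they agree after permuting indices within these sets. Their total contribution has second moment
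$$\lesssim\sum_{\substack{n_1-n_2+n_3-n_4=0\\|n_1-n_2|>L}}(n_1^2+n_2^2)\prod_i\langle n_i\rangle^{-2},$$
which is the tail of a convergent series.

The remaining terms add up to $2\pi\sum_{|k|\le M}|u_k|^2X_k$, where $X_k=\sum_{|n|\le M,\,|n-k|>L}n|u_n|^2$. Since $n/a_n$ is odd, bounding the variance and the mean gives
$$\|X_k\|_{L^2(\gamma)}\lesssim\Big(\sum_{|n-k|>L}\langle n\rangle^{-2}\Big)^{1/2}+\sum_{||n|-L|\le|k|}\langle n\rangle^{-1}.$$
The right side is $O(\log(2+|k|))$, and it tends to zero for fixed $k$. Cauchy–Schwarz and dominated convergence in $k$ finish the proof. ∎

Thus $\mathcal V(P_Mu)$ and $\mathcal N(P_Mu)$ converge in probability. Define $d\mu=e^{-\mathcal N/2}d\gamma$.

**Lemma 9.** $G_*\nu=\mu$.

*Proof.* For $s=1$ we have $Q_\phi(w)=j(w)[\phi_x]+\frac12\int\phi_x^2|w|^2$. Put $h=|w|^2-m$. By (1) and Lemma 8,
$$-2\log\frac{dG_*\gamma}{d\gamma}(w)=2\mathcal I(w)-2m\,j(w)[1]+\int h^2|w|^2. \tag{13}$$

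Apply (7) to $w$, with $\sigma=3/4$ and $g=e^{i\phi}$. One integration by parts gives $\int f\,(j(\tilde v)-j(v))=O(M^{-1/2})$. Hence, almost surely and for all $\phi\in\mathcal T$ at once,
$$j(e^{i\phi}w)[f]=j(w)[f]+\int f\phi_x|w|^2 .$$
Take $\phi=P_NJ(w)$ and use (6). For $u=G^{-1}w$ we obtain $j(u)[f]=j(w)[f]+\int fh|w|^2$ almost surely. By linearity this holds for all trigonometric polynomials $f$ at once.

Now take $f=P_L|w|^2=P_L|u|^2$. The law of $u$ is equivalent to $\gamma$, so Lemma 8 applies to both $u$ and $w$. It gives $\mathcal I(u)=\mathcal I(w)+\int h|w|^4$. Therefore
$$\mathcal V(G^{-1}w)=-\tfrac32\mathcal I(w)-\int|w|^6+\tfrac32m\int|w|^4 .$$
Adding (13) gives exactly $\mathcal N(w)$. ∎

### 5.2 Integrability on compact sets

In the next lemma, compactness in $L^2$ replaces smallness of the mass. The proof follows the variational approach of [BaG].

**Lemma 10.** *If $K\subset L^2$ is compact and $1\le p<\infty$, then $\sup_N\int_Ke^{p|\mathcal N(P_Nv)|}d\gamma(v)<\infty$.*

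*Proof.* Let $y=P_Nu$, where $u$ has law $\gamma$. We use the dual form of Talagrand's inequality [BG]: for bounded Borel $F$ on $E_N$,
$$\log\mathbb E\,e^{F(y)}\le\mathbb E\sup_{h\in E_N}\Big(F(y+h)-\tfrac12\|h\|_{H^1}^2\Big),\qquad\|h\|_{H^1}^2=\langle h,Ah\rangle. \tag{14}$$

Let $R$ bound the $L^2$ norm on $K$. Given $\delta>0$, choose $L$ such that all the sets $P_NK$ lie in
$$K'=\{v:\ \|v\|_2\le R,\ \|(1-P_L)v\|_2\le\delta\}.$$
We apply (14) to $F=p|\mathcal N|1_{K'}$. Below, $Z\ge1$ denotes random variables that do not depend on $h$ and whose moments are bounded uniformly in $N$. For example, $\|y\|_\infty\le Z$.

We claim that for each monomial $P$ in $y,\bar y$ of degree at most three,
$$\|P\,\bar y_x\|_{H^{-1}}\le Z. \tag{15}$$
The covariance function $c$ of $y$ satisfies $c'(0)=0$. So Wick's rule gives
$$\mathbb E\big[(P\bar y_x)(x)\,\overline{(P\bar y_x)(x')}\big]=-c''(x-x')\,\mathbb E\big[P(x)\overline{P(x')}\big]+O\big(|c'(x-x')|^2\big).$$
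Convolution with $c''$ is bounded on $L^2$, and $\|c'\|_2\lesssim1$, uniformly in $N$. Hence all Fourier coefficients of $P\bar y_x$ have uniformly bounded second moments. Summation against $\langle k\rangle^{-2}$ and Gaussian hypercontractivity give (15).

Let $v=y+h\in K'$, and put $H=1+\|h\|_{H^1}$. Every interval of length $1/H$ contains a point where $|v|\le RH^{1/2}$. On such an interval $h$ oscillates by at most $H^{1/2}$. Therefore
$$\|v\|_\infty\le(R+1)H^{1/2}+2\|y\|_\infty,\qquad\|h\|_\infty\le ZH^{1/2},\qquad\|h\|_2\le Z .$$
Splitting one factor $v$ at frequency $L$ gives
$$\Big|\int v^2\bar v\,\bar h_x\Big|\le H\big(\delta\|v\|_\infty^2+R\|v\|_\infty\|P_Lv\|_\infty\big)\le2(R+1)^2\delta H^2+ZH^{3/2}.$$

Next expand $v=y+h$ in $\int v^2\bar v\,\bar y_x$. By (15), the terms with at most two factors $h$ are bounded by $Z(1+\|h\|_\infty)H\le ZH^{3/2}$. After integration by parts, the term with three factors $h$ is bounded by $3\|y\|_\infty\|h\|_\infty\|h\|_2H\le ZH^{3/2}$.

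Finally, $|\int v\bar v_x|\le ZH$ by (15), and $\int|v|^4\le R^2\|v\|_\infty^2\le ZH$. Altogether,
$$|\mathcal N(v)|\le(R+1)^2\delta H^2+ZH^{3/2}.$$
Choose $\delta$ with $p(R+1)^2\delta\le1/8$. Then the supremum in (14) is at most $CZ^4$. ∎

Put $d\mu_N=e^{-\mathcal N(P_Nv)/2}d\gamma$. By Lemmas 8 and 10, on each compact set $K\subset L^2$ the density of $\mu_N$ converges to that of $\mu$ in $L^2(K,\gamma)$. In particular $\mu(K)<\infty$.

### 5.3 The deterministic local theory

Let $B_R$ be the closed ball of radius $R$ in $\mathcal Y$. It is compact in $L^2$. Let $\mathsf T_t$ be the local flow on $\mathcal Y$ of the gauged equation
$$v_t-iv_{xx}=-v^2\bar v_x+\tfrac i2|v|^4v-im|v|^2v-i\Big(\tfrac1\pi\int j(v)+\tfrac1{4\pi}\int|v|^4-m^2\Big)v .$$
Let $\mathsf T^N_t$ be the flow on $E_N$ obtained by applying $P_N$ to the right side. We use the following published results. None of them assumes small mass.

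**(F1)** The map $G$ is a homeomorphism of $L^2$ and of $\mathcal Y$. The local DNLS flow on $\mathcal Y$ is $\mathsf S_t=G^{-1}\tau_t\mathsf T_tG$, where $\tau_tv=v(\cdot+2tm(v))$. Its solutions depend continuously on the data and are limits of smooth solutions. See [GH] and [NORS, §2.1].

**(F2)** The flow $\mathsf T_t^N$ preserves $m$ and Lebesgue measure on $E_N$. See [NORS, Lemmas 3.1 and 4.1].

**(F3)** There are $c,C,\beta>0$ with the following property. If $R\ge1$ and $|t|\le cR^{-\beta}$, then $\mathsf T_t$ is defined on $B_R$, and uniformly for $v\in B_R$,
$$\|\mathsf T_t^NP_Nv\|_{\mathcal Y}\le CR,\qquad\|\mathsf T^N_tP_Nv-\mathsf T_tv\|_2\to0,\qquad\mathcal E(\mathsf T^N_tP_Nv)-\mathcal E(P_Nv)\to0 .$$
See [GH, Theorem 7.2] and [NORS, Theorem 3.2, Lemma 3.3 and Theorem 4.2].

### 5.4 Invariance

Let $|t|\le cR^{-\beta}$. The bijection $\widetilde{\mathsf T}^N_t=\mathsf T_t^NP_N+(1-P_N)$ maps $B_R$ into $B_{R'}$, where $R'=(C+1)R$. By (F2), (F3) and a change of variables, every bounded continuous $f\ge0$ on $L^2$ satisfies
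$$\int_{B_R}f\circ\widetilde{\mathsf T}_t^N\,d\mu_N\le e^{o(1)}\int_{B_{R'}}f\,d\mu_N .$$
The densities converge on the compact set $B_{R'}$. Letting $N\to\infty$ gives
$$(\mathsf T_t)_*(\mu|_{B_R})\le\mu. \tag{16}$$

We now globalise by Bourgain's argument [Bo], using Theorem 4 in place of a mass cutoff. Put
$$K_\ell=G\big((G^{-1}B_\ell)^*\big),\qquad\ell=1,2,\dots$$
These sets are compact in $L^2$, they increase with $\ell$, and they cover $\mathcal Y$. Since $G$ commutes with translations, (F1) and Theorem 4 show that $\mathsf T_t$ preserves each $K_\ell$.

Fix $K=K_\ell$ and a time $T\ne0$. Given $R$, put $n=\lceil|T|R^\beta/c\rceil$ and $t=T/n$. Define
$$\Omega_0=K\cap B_R,\qquad\Omega_{k+1}=\{v\in\Omega_k:\ \mathsf T_{(k+1)t}v\in B_R\}.$$
We claim that $(\mathsf T_{kt})_*(\mu|_{\Omega_k})\le\mu|_{K\cap B_R}$. This is clear for $k=0$. If it holds for $k$, then (16) and the invariance of $K$ give
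$$(\mathsf T_{(k+1)t})_*(\mu|_{\Omega_k})\le\mu|_K .$$
This proves the claim for $k+1$. It also shows that $\mu(\Omega_k\setminus\Omega_{k+1})\le\mu(K\setminus B_R)$. By Cauchy–Schwarz and Fernique's theorem,
$$\mu(K\setminus\Omega_n)\le(n+1)\,\mu(K\setminus B_R)\le C_{K,T}\,R^\beta\,\gamma\big(\|v\|_{\mathcal Y}>R\big)^{1/2}\to0\qquad(R\to\infty).$$

So almost every solution starting in $K$ exists up to time $T$, and $(\mathsf T_T)_*(\mu|_K)\le\mu|_K$. Both measures have the same finite mass, so they are equal. Since $\ell$ and $T$ are arbitrary, $\mathsf T_t$ is almost surely global and preserves $\mu$.

Given the moduli $|v_n|$, the map $\tau_t$ rotates each Fourier coefficient by a fixed angle. So it preserves $\gamma$. It also preserves each $\mathcal N(P_N\cdot)$, and hence $\mu$. By (F1) and Lemma 9, $\mathsf S_t$ is almost surely global and preserves $\nu$. Conservation of mass then gives the invariance of $1_{\{\|u\|_2\le B\}}\nu$.

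Finally, the sets $G^{-1}K_\ell$ are invariant and have finite positive $\nu$-measure. Hence
$$\sum_{\ell\ge1}2^{-\ell}\,\frac{\nu|_{G^{-1}K_\ell}}{\nu(G^{-1}K_\ell)}$$
is an invariant probability measure equivalent to $\gamma_1$. ∎
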